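\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\Aff{\mathbb{A}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\OO{\mathcal{O}}
\def\E{\mathcal{E}}
\def\W{\mathcal{W}}
\def\Par{\mathcal{P}}
\def\PGL{\operatorname{PGL}}
\def\Pic{\operatorname{Pic}}
\def\Sing{\operatorname{Sing}}

\begin{document}

\title[Universality of equisingular strata of nodal surfaces]{Real Representatives and Universality of Equisingular Strata of Nodal Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

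\subjclass[2020]{Primary 14J10; Secondary 14J17, 14J70, 14P25, 05B35}
\keywords{Nodal surface, equisingular stratum, real representative, even set of nodes, Mn\"ev universality}

\begin{abstract}
We prove that every quasi-projective variety over $\Q$ is, up to a tower of open subsets of projective bundles, the space of all nodal surfaces in $\PP^3$ with a fixed degree and a fixed homological type. Hence, in every large even degree, there are connected real strata of nodal surfaces without real representatives, and the homological type does not decide whether such a representative exists. It also follows that the absolute Galois group acts faithfully on the deformation classes of nodal surfaces.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}
Surfaces in this paper are complex unless a field of definition is named. A \emph{$\Q$-variety} is a reduced quasi-projective scheme over $\Q$, possibly reducible; its points and components are understood over $\CC$.

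\subsection{Motivation and historical remarks}
An equisingular deformation class of curves or surfaces is \emph{real} if it is preserved by complex conjugation. Must such a class have a real member? For the classical models of $K3$-surfaces the answer is almost always yes. Akyol and Degtyarev~\cite{AD} found an exception among plane sextics, and G\"une\c{s} Akta\c{s}~\cite{GA1} found two among nonspecial quartics. The list for all simple quartics, recently completed by Degtyarev and G\"une\c{s} Akta\c{s} (see~\cite{GA2}), has three entries. These results rest on two consequences of the theory of periods. First, the \emph{homological type}, \emph{i.e.}, the intersection lattice together with the polarization and the exceptional classes, determines the deformation class up to conjugation. Second, a class has a real member exactly when its homological type has a suitable involution.

Very little is known about surfaces of higher degree in $\PP^3$, even if all singular points are nodes. The basic invariant in this case is the binary code of even sets of nodes, introduced by Beauville~\cite{Beauville}. Catanese~\cite{CatNodal} showed that the extended code determines the deformation class of a nodal $K3$-surface, and the same monograph lists the description of the components in higher degrees among the main open questions. The spaces of nodal surfaces are smooth in degrees up to $7$, but not in general, see Kloosterman~\cite{Kloosterman}. We know of no earlier example of a real class of nodal surfaces in $\PP^3$ without real members.

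In the opposite direction, Mn\"ev~\cite{Mnev} and Lafforgue~\cite{Lafforgue} proved that the spaces of plane configurations with fixed combinatorics are essentially arbitrary. Vakil~\cite{Vakil} transferred the local part of this statement, on singularities, to many moduli spaces. Global phenomena are known for abstract surfaces of general type: Bauer, Catanese, and Grunewald~\cite{BCG1} found real components without real points, and the Galois action on components was studied in~\cite{EV,BCG2}. These constructions use abelian covers or quotients of products of curves, and they do not produce nodal surfaces in $\PP^3$. Our purpose is to show that Mn\"ev's theorem holds for nodal surfaces in its global form, with the homological type in the role of the combinatorics.

\subsection{Principal results}
Let $d\ge4$ be even, and let $\M_d(\nu)\subset|\OO_{\PP^3}(d)|$ be the stratum of surfaces with $\nu$ nodes and no other singular points. For $X\in\M_d(\nu)$, let $\tilde X$ be the minimal resolution, and let $h,e_p\in H_2(\tilde X;\Z)$ be the classes of a plane section and of the exceptional curve $E_p$ over a node $p$. The \emph{(extended) code} of $X$ is
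\[
\K(X):=\Bigl\{(N,\epsilon)\Bigm| N\subset\Sing X,\ \epsilon\in\{0,1\},\ \epsilon h+\sum_{p\in N}e_p\in2H_2(\tilde X;\Z)\Bigr\}.
\]
In general, a \emph{code} on a finite set $\Sigma$ is a subspace $\K\subset\mathbb{F}_2^{\Sigma}\oplus\mathbb{F}_2$, and isomorphisms of codes are induced by bijections of the underlying sets. We denote by $\M_d(\K)$ the set of \emph{all} nodal surfaces of degree $d$ whose code is isomorphic to $\K$. It is a $\Q$-variety and a union of equisingular deformation classes, \emph{i.e.}, of connected components of $\M_d(|\Sigma|)$, see Lemma~\ref{l.constant}.

A morphism $Y\to Z$ of $\Q$-varieties is an \emph{elementary fibration} if it identifies $Y$ with an open subset, meeting every fiber, of the projectivization of a vector bundle on $Z$. A \emph{rational fibration} is a composition of elementary ones. Such a morphism is smooth, has irreducible rational fibers, induces a bijection of connected components, and is surjective on $K$-points for every field $K\supset\Q$.

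\begin{theorem}\label{t.main}
Let $V$ be a nonempty $\Q$-variety. For each sufficiently large even $d$, there exist a code $\K$ and a $\PGL_4$-invariant rational fibration
\[
\M_d(\K)\longrightarrow V.
\]
Moreover, $\M_d(\K)$ is the set of all nodal surfaces of degree $d$ that have one particular homological type.
\end{theorem}

Thus, both consequences of the theory of periods mentioned above fail in high degrees. For real representatives we have the following statement.

\begin{corollary}\label{c.real}
For each sufficiently large even $d$, there exist
\begin{enumerate}
\item a smooth real deformation class of nodal surfaces of degree $d$ in which no surface is projectively equivalent to its conjugate, and whose homological type is shared by no other class;
\item two real deformation classes of nodal surfaces of degree $d$ that are Galois conjugate and have the same homological type, exactly one of which contains a real surface.
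\end{enumerate}
\end{corollary}

\begin{corollary}\label{c.arith}
The group $\operatorname{Gal}(\bar\Q/\Q)$ acts faithfully on the set of deformation classes of nodal surfaces in $\PP^3$, and a single homological type can be shared by any finite number of classes. In each sufficiently large even degree, some smooth class is defined over $\Q$ and contains surfaces over $\R$ and over every $\Q_p$, but none over $\Q$.
\end{corollary}

\begin{corollary}\label{c.hard}
The problem of deciding whether a given code is the code of a real nodal surface of a given degree is hard for the existential theory of the reals; in particular, it is NP-hard. An algorithm for the same problem over $\Q$ would solve Hilbert's tenth problem over $\Q$.
\end{corollary}

All these statements are proved in \S\ref{s.appl}. The proof uses \emph{tropes}, \emph{i.e.}, planes tangent to a surface along a curve. We consider surfaces with many tropes, \emph{any three of which meet at a node}. The code of such a surface forces the tropes to exist and records exactly which of them are concurrent. Therefore, the arrangement of tropes can neither disappear nor degenerate anywhere in $\M_d(\K)$.

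\subsection{Contents of the paper}
In \S\ref{s.codes}, we collect the properties of codes and show that tropes can be recognized from the code (Proposition~\ref{p.weight}). In \S\ref{s.arr}, we deduce from Mn\"ev's theorem its version for arrangements of planes with only double lines and at most quadruple points (Theorem~\ref{t.patterns}). In \S\ref{s.tropes}, we assign a code to each combinatorial type of such arrangements and describe all surfaces with this code (Theorem~\ref{t.tropes}). The principal results are derived in \S\ref{s.appl}.

\section{Nodal surfaces and codes}\label{s.codes}
From now on, $d=2k\ge4$, and $S_e$ is the space of forms of degree $e$ on $\PP^3$.

\subsection{Codes and homological types}
Let $X\in\M_d(\nu)$. By Atiyah~\cite{Atiyah}, the pair $(\tilde X,h)$ is a deformation of a smooth surface of degree $d$. Hence, $\tilde X$ is simply connected, $\Pic\tilde X$ is a primitive sublattice of $H_2(\tilde X;\Z)$, and $h$ is a primitive vector. The canonical class is $(d-4)h$. The lattice $H_2(\tilde X;\Z)$ is even and unimodular, its rank is $b_2=d^3-4d^2+6d-2$, and its inertia indices satisfy $3\le\sigma_+<\sigma_-$.

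\begin{lemma}\label{l.constant}
The surfaces with at worst nodes form an open subset of $|\OO(d)|$, on which the number of nodes is upper semicontinuous. Locally on $\M_d(\nu)$, the nodes are holomorphic functions of the surface, and the code is constant under the resulting identification of nodes. Each $\M_d(\K)$ is a $\Q$-variety, open and closed in the corresponding stratum $\M_d(\nu)$.
\end{lemma}

\begin{proof}
Near a node of $X$, an affine equation of a close surface has a unique critical point. This point is nondegenerate and depends holomorphically on the equation, and a close surface has no singular points other than these. On $\M_d(\nu)$ all of them are nodes. Blowing them up resolves the family simultaneously, so that the lattices with the classes $h$, $e_p$ form a local system. Finally, the code can be defined by divisibility in $\Pic\tilde X$, and so it is preserved by all automorphisms of $\CC$.
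\end{proof}

The \emph{homological type} of $X$ is the isomorphism class of the lattice $H_2(\tilde X;\Z)$ equipped with the vector $h$ and the sublattice $\bigoplus\Z e_p$.

\begin{lemma}\label{l.type}
If $2\nu+4\le b_2$, two surfaces in $\M_d(\nu)$ have the same homological type if and only if their codes are isomorphic.
\end{lemma}

\begin{proof}
An isomorphism of homological types permutes the vectors $\pm e_p$ and hence preserves the code. Conversely, let $x=\gamma h+\sum\alpha_pe_p$ be an integral class with $\gamma,\alpha_p\in\Q$. Then $2\alpha_p=-x\cdot e_p\in\Z$, and $2\gamma\in\Z$ because $h$ is primitive. Thus, the code determines the primitive hull $A$ of $\Z h\oplus\bigoplus\Z e_p$, which has signature $(1,\nu)$. By Nikulin~\cite[Theorem 1.14.4]{Nikulin}, a primitive embedding of $A$ in an even unimodular lattice is unique up to isometry if the orthogonal complement is indefinite and its rank exceeds the number of generators of $A^\vee\!/A$ by at least $2$. These conditions hold, since $\sigma_+\ge3$, $\sigma_->b_2/2>\nu$, and $b_2-(\nu+1)\ge(\nu+1)+2$.
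\end{proof}

\subsection{Tropes}
We begin with an elementary fact about unions of planes.

\begin{lemma}\label{l.glue}
Let $\Pi_i=\{L_i=0\}$, $i=1,\dots,m$, be distinct planes, no three of which contain a common line. Forms $f_i$ of the same degree on $\Pi_i$ that agree on all lines $\Pi_i\cap\Pi_j$ are the restrictions of a form on $\PP^3$, which is unique modulo $L_1\cdots L_m$.
\end{lemma}

\begin{proof}
By induction, some form $f$ restricts to $f_1,\dots,f_{m-1}$. The difference $f_m-f|_{\Pi_m}$ vanishes on $m-1$ distinct lines, so it is the restriction of a form $L_1\cdots L_{m-1}g$. Add this form to $f$. The uniqueness is clear.
\end{proof}

A plane $\Pi=\{L=0\}$ is a \emph{trope} of a nodal surface $X=\{F=0\}$ if $F|_\Pi$ is a square, \emph{i.e.}, $F=w^2+LB$ with $w\in S_k$ and $B\in S_{2k-1}$. The first statement below is classical (see~\cite{CatBabbage,Endrass} for the general theory of contact surfaces).

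\begin{lemma}\label{l.tropes}
Let $X=\{F=0\}$ be a nodal surface of degree $2k$.
\begin{enumerate}
\item The nodes on a trope $\Pi$ are the common points of the curves $w=0$ and $B=0$ in $\Pi$, and these curves are smooth and transversal at them. The set $N$ of these nodes has $k(2k-1)$ elements and spans $\Pi$, and $(N,1)\in\K(X)$.
\item The intersection line of two tropes contains exactly $k$ nodes and no other points of $X$. It lies in no third trope.
\item Let $\Pi_1,\Pi_2,\Pi_3$ be distinct tropes through one node. Write $F|_{\Pi_i}=w_i^2$, so that $w_i=\varepsilon_{ij}w_j$ on $\Pi_i\cap\Pi_j$ with $\varepsilon_{ij}=\pm1$. Then $\varepsilon_{12}\varepsilon_{13}\varepsilon_{23}=-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At a point of $X\cap\Pi$ we have $dF=B\,dL$. If $B$ vanishes there, the quadratic part of $F$ is $(dw)^2+dL\,dB$, and it is nondegenerate exactly when $dw$, $dL$, $dB$ are independent. B\'ezout's theorem gives $|N|$. It also shows that a line containing $N$ would be a common component of the two curves, so $N$ spans $\Pi$. The divisor of $L$ on $\tilde X$ has the form
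\begin{equation}\label{e.trope}
2\tilde C+\sum_{p\in N}E_p,
\end{equation}
where $\tilde C$ has no exceptional components. Hence, $(N,1)\in\K(X)$.

(2) A trope through a smooth point of $X$ is the tangent plane at this point. Therefore, the intersection line $\ell$ meets $X$ only at nodes. In the projectivized tangent space at such a node, $X$ gives a smooth conic and each trope gives a tangent line to it. Two distinct tangents meet off the conic, at a point that lies on no third tangent. Hence, each zero of $F|_\ell$ has multiplicity exactly $2$, and $\ell$ lies in no third trope.

(3) Otherwise, after changing the signs of the $w_i$, all $\varepsilon_{ij}$ equal $1$. By Lemma~\ref{l.glue}, the $w_i$ are the restrictions of one form $w$, and $F=w^2+L_1L_2L_3G$. The quadratic part of this form at the common point has rank at most $1$, a contradiction.
\end{proof}

\subsection{Words of small weight}
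The next proposition is the converse of Lemma~\ref{l.tropes}(1). Endra\ss~\cite{Endrass} proved statement (1) for $d\le8$, and a sharp form of (2) in even degrees $d\le10$. The proof below follows the classical method of restriction to a plane section. The absence of gaps in \eqref{e.split} is a form of the connectedness of the numerical character of Gruson and Peskine~\cite{GP}, \emph{cf.}~\cite{LV}.

\begin{proposition}\label{p.weight}
Let $X$ be a nodal surface of degree $2k$, and let $(N,\epsilon)\in\K(X)$.
\begin{enumerate}
\item If $\epsilon=1$, then $|N|\ge k(2k-1)$. In the case of equality, $N$ is the set of nodes on a trope.
\item If $\epsilon=0$ and $N\ne\varnothing$, then $|N|\ge k^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D=\frac12(\epsilon h-\sum_{p\in N}e_p)\in\Pic\tilde X$. A general plane section $C$ is a smooth plane curve missing the nodes, and $\eta:=\OO(D)|_C$ satisfies $\eta^2\cong\OO_C(\epsilon)$.

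\smallskip\noindent\emph{Step 1: the splitting type.}
Choose coordinates in the plane of $C$ with $(0:0:1)\notin C$, and let $f=(x:y)\colon C\to\PP^1$. Write $f_*\eta=\bigoplus_{j=0}^{d-1}\OO(-a_j)$ with $a_0\le\dots\le a_{d-1}$. We claim that
\begin{equation}\label{e.split}
a_{j+1}\le a_j+1,\qquad a_j+a_{d-1-j}=d-1-\epsilon.
\end{equation}
Suppose that $a_{j+1}\ge a_j+2$, and let $\E=\bigoplus_{i\le j}\OO(-a_i)$. For reasons of degree, the multiplication $z\colon f_*\eta\to f_*\eta(1)$ maps $\E$ to $\E(1)$. The generic fiber of $\E$ is then a nonzero proper $\CC(C)$-subspace of the generic fiber of $\eta$, which is impossible. The second relation follows from duality: the relative dualizing sheaf of $f$ is $\OO_C(d-1)$, so $(f_*\eta)^\vee\cong f_*\eta(d-1-\epsilon)$.

Put $\beta_j=a_j-j+\epsilon/2$ and $s_j=d-1-2j$. By \eqref{e.split}, the sequence $\beta_j$ is nonincreasing, $\beta_{d-1-j}=-\beta_j$, and $s_j-2\beta_j=a_{d-1-j}-a_j$. Hence,
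\begin{equation}\label{e.range}
0\le\beta_j\le s_j/2\qquad\text{for }0\le j<k.
\end{equation}

\smallskip\noindent\emph{Step 2: the basic inequality.}
Let $\phi(x)=(x+1)(x+2)/2$. The Hilbert polynomial of $X$ is $\sum_{j=0}^{d-1}\phi(t-j)$, and $e_p^2=-2$, so the Riemann--Roch theorem gives
\[
\chi(D+th)=\sum_{j=0}^{d-1}\phi(t+\epsilon/2-j)-\frac{|N|}4 .
\]
For $t\gg0$ we have $h^2(D+th)=0$. The exact sequences of restriction to $C$ then give
\begin{equation}\label{e.restr}
\chi(D+th)\le h^0(D+th)\le\sum_{i\le t}h^0(\eta(i))=\sum_{j=0}^{d-1}\phi(t+\epsilon/2-j-\beta_j).
\end{equation}
Since $\phi(x)-\phi(x-\beta)=\beta(x+\frac32)-\frac12\beta^2$, pairing the terms $j$ and $d-1-j$ yields
\begin{equation}\label{e.basic}
|N|\ge4\sum_{j=0}^{k-1}\beta_j(s_j-\beta_j).
\end{equation}
If \eqref{e.basic} is an equality, then so is \eqref{e.restr}, and the map $H^0(D)\to H^0(\eta)$ is onto.

\smallskip\noindent\emph{Step 3: the case $\epsilon=1$.}
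Here $\beta_j\in\frac12+\Z$, so $\beta_j\ge\frac12$ for $j<k$. The function $\beta(s-\beta)$ increases strictly on $[0,s/2]$. Therefore, \eqref{e.range} and \eqref{e.basic} give
\[
|N|\ge\sum_{j<k}(2s_j-1)=2k^2-k.
\]
In the case of equality, $\beta_0=\frac12$ and \eqref{e.basic} is an equality. Then $a_0=0$, so $H^0(\eta)\ne0$, and $D$ is the class of an effective divisor $D'$. The divisor $2D'+\sum_{p\in N}E_p\in|h|$ is the pull-back of a plane $\Pi$. All multiplicities of the cycle $X\cap\Pi$ are even, so $\Pi$ is a trope. Comparing the parities of the coefficients with those in \eqref{e.trope}, we get $N=\Pi\cap\Sing X$.

\smallskip\noindent\emph{Step 4: the case $\epsilon=0$.}
The double cover of $\tilde X$ branched along $\sum_{p\in N}E_p\ne0$ is irreducible. By Bertini's theorem, the preimage of $C$ is connected, so $\eta$ is nontrivial. Let $t$ be the largest integer with $4t<d$. We claim that
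\begin{equation}\label{e.few}
h^0(\eta(t))\le\phi(t-1).
\end{equation}
Fix an isomorphism $\eta^2\cong\OO_C$. The product of two sections of $\eta(t)$ is then a ternary form of degree $2t$. Assume that there is a section $\sigma_1\ne0$, and write $\sigma_1^2=ug_1^2$ with $u$ squarefree. If $u$ were constant, $\sigma_1$ and $g_1$ would have the same divisor and $\eta$ would be trivial. Hence, $\deg g_1\le t-1$. For any section $\sigma$, the relation $\sigma^2\cdot\sigma_1^2=(\sigma\sigma_1)^2$ holds in the polynomial ring, as $4t<d$. It follows that $\sigma^2=ug^2$ for a form $g$ with $\deg g=\deg g_1$, and $\sigma=\pm\sigma_1g/g_1$. This proves \eqref{e.few}.

On the other hand,
\[
h^0(\eta(t))\ge\sum_{j=0}^t(t+1-a_j)=\phi(t)-\sum_{j=0}^t\beta_j .
\]
Thus, $\sum_{j\le t}\beta_j\ge t+1\ge k/2$. For $j\le t$ we have $s_j\ge k$, and so $s_j-\beta_j\ge k/2$ by \eqref{e.range}. Now \eqref{e.basic} gives $|N|\ge k^2$.
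\end{proof}

\section{Arrangements of planes}\label{s.arr}
\subsection{Patterns}
A \emph{pattern} $T$ on a finite set $I$ is a collection of four-element subsets, called \emph{blocks}, any two of which have at most two common elements. It is \emph{asymmetric} if no nontrivial permutation of $I$ preserves the set of blocks. A \emph{vertex} of $T$ is either a block or a triple contained in no block; each triple is contained in exactly one vertex.

\begin{definition}
The \emph{realization space} $R(T)$ is the $\Q$-variety of the collections of planes $(\Pi_i)_{i\in I}$ in $\PP^3$ such that any three meet in a single point, and four have a common point if and only if their indices form a block.
\end{definition}

In a realization, we put $\ell_{ij}=\Pi_i\cap\Pi_j$. Each vertex $J$ gives a point $p_J$, which lies exactly on the planes $\Pi_i$ with $i\in J$.

\begin{theorem}\label{t.patterns}
For every nonempty $\Q$-variety $V$, there exist an asymmetric pattern $T$ and a $\PGL_4$-invariant rational fibration $R(T)\to V$.
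\end{theorem}

The proof occupies the rest of this section.

\subsection{Configurations of points}\label{ss.points}
A \emph{simple matroid of rank $3$} on $\{1,\dots,n\}$ is a family of proper subsets with at least two elements each, called \emph{flats}, such that each pair lies in exactly one flat. A realization is a collection of distinct points $P_1,\dots,P_n\in\PP^2$ whose maximal collinear subsets are the flats. We use the following form of Mn\"ev's theorem. It is proved for affine schemes of finite type over $\Z$, and we apply it to a model of $V$.

\begin{theorem}[{Lafforgue~\cite[Th\'eor\`eme 1.14]{Lafforgue}, see also~\cite[Theorem 5.3]{Cartwright}}]\label{t.mnev}
Let $V$ be an affine $\Q$-variety. There is a simple matroid of rank $3$ with the following property. No three of the elements $1,2,3,4$ lie in a flat, and the space $U$ of the realizations in which $P_1,\dots,P_4$ is the standard frame is isomorphic to an open subset of some $V\times\Aff^r$ that projects onto $V$.
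\end{theorem}

By Jouanolou~\cite{Jouanolou}, every $\Q$-variety is the base of a torsor under a vector bundle whose total space is affine. Such a torsor is the complement of a hyperplane subbundle in the projectivization of a vector bundle, so it is an elementary fibration. Thus, for any $\Q$-variety $V$, we obtain a matroid and a rational fibration $U\to V$.

Let $U'$ be the space of the realizations by points $P_i=(x_i,y_i)\in\Aff^2$ such that
\[
P_1=(0,0),\quad P_2=(1,1),\quad\text{and}\quad x_i\ne x_j,\ y_i\ne y_j\ \text{ for }i\ne j.
\]
Each realization is uniquely of the form $gu$ with $g\in\PGL_3$ and $u\in U$, and the conditions on $P_1$, $P_2$ are four linear equations on $g$. Hence, $U'$ is open in $\PP^4\times U$. It projects onto $U$: take general affine coordinates and then shift and rescale each of them. Thus, $U'\to U$ is an elementary fibration.

\subsection{Configurations of lines}
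Define a bipartite graph $\Gamma$ as follows. One part is $\{0,1,\dots,n\}$, and the other consists of the flats $\lambda$ and two more symbols $a$, $b$. Both $a$ and $b$ are adjacent to all of $0,\dots,n$. A flat $\lambda$ is adjacent to $0$ and to the elements $i\in\lambda$.

Let $\Lambda$ be the $\Q$-variety of the collections of lines $(l_v)_{v\in\Gamma}$ in $\PP^3$ such that, for $u\ne v$, the lines $l_u$ and $l_v$ meet if and only if $u$ and $v$ are adjacent. (See~\cite{HMPS} for a general study of such spaces.) These lines are distinct: if $u$ and $v$ are adjacent, then $v$ has a second neighbor, which is not adjacent to $u$.

\begin{lemma}\label{l.lines}
There is a $\PGL_4$-invariant rational fibration $\Lambda\to U'$.
\end{lemma}

\begin{proof}
Let $\lambda_0$ be the flat containing $1$ and $2$. Then $l_a,l_b,l_{\lambda_0}$ are pairwise skew, and $l_0,l_1,l_2$ are three distinct common transversals. The group $\PGL_4$ acts simply transitively on such sextuples. Hence, $\Lambda\cong\PGL_4\times\Lambda'$, where $\Lambda'$ consists of the collections in which these six lines are in a fixed position. In particular, $\Lambda\to\Lambda'$ is an invariant elementary fibration.

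We choose the position as follows. Write $\PP^3=\PP(\CC^2\oplus\CC^2)$, let $l_a$, $l_b$ be the two summands, and let $l_{\lambda_0}$ be the diagonal. The common transversals of $l_a$ and $l_b$ are the lines $t(x,y)$ that join $x\in l_a=\PP^1$ to $y\in l_b=\PP^1$. We take $l_0=t(\infty,\infty)$, $l_1=t(0,0)$, and $l_2=t(1,1)$.

Two lines $t(x,y)$, $t(x',y')$ are skew exactly when $x\ne x'$ and $y\ne y'$. So, for a point of $\Lambda'$ and $i\ge1$, we have $l_i=t(x_i,y_i)$, where the $x_i$ are finite and distinct, and so are the $y_i$. A line skew to $l_a$ and $l_b$ is the graph of an invertible matrix, and it meets $t(x,y)$ exactly when this matrix takes $x$ to $y$. Since $l_\lambda$ meets $l_0$, its matrix is
\[
c_\lambda\begin{pmatrix}\alpha_\lambda&\gamma_\lambda\\0&1\end{pmatrix},\qquad c_\lambda\alpha_\lambda\ne0,
\]
and $l_\lambda$ meets $l_i$ if and only if $y_i=\alpha_\lambda x_i+\gamma_\lambda$. Therefore, the points $(x_i,y_i)$ form an element of $U'$.

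Conversely, on $U'$ the line through the points of a flat $\lambda$ has an equation $y=\alpha_\lambda x+\gamma_\lambda$, where $\alpha_\lambda\ne0$ and $\gamma_\lambda$ are regular functions. It remains to choose the numbers $c_\lambda\ne0$, with $c_{\lambda_0}=1$, so that the lines $l_\lambda$ are pairwise skew. This means that
\[
(c_\lambda\alpha_\lambda-c_\mu\alpha_\mu)(c_\lambda-c_\mu)\ne0\qquad\text{for }\lambda\ne\mu,
\]
which is a nonempty open condition over each point of $U'$. Thus, $\Lambda'\to U'$ is an elementary fibration.
\end{proof}

\subsection{From lines to planes}
Let $I_0=\Gamma\times\{1,2\}$, and let $T_0$ be the pattern whose blocks are the sets $\{u,v\}\times\{1,2\}$ with $u$ and $v$ adjacent.

\begin{lemma}\label{l.planes}
The formula $l_v=\Pi_{(v,1)}\cap\Pi_{(v,2)}$ defines a rational fibration $R(T_0)\to\Lambda$.
\end{lemma}

\begin{proof}
The lines $l_u$ and $l_v$ meet exactly when their four planes have a common point. Hence, the map is well defined, and it identifies $R(T_0)$ with an open subset of the tower of $\PP^1$-bundles over $\Lambda$ that parametrizes two planes through each line. We need to show that this subset meets each fiber.

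Each triple is contained in a quadruple that is not a block, and the fibers are irreducible. So it suffices to show, for one such quadruple at a time, that the equations of its four planes can be chosen linearly independent. These equations range independently over the two-dimensional spaces $A_1,\dots,A_4$ of linear forms vanishing on the corresponding lines. By Rado's theorem~\cite{Rado}, independent representatives exist provided that any $j$ of these spaces span a space of dimension at least $j$. This is obvious for $j\le2$. Three indices involve at least two distinct lines, which settles $j=3$. Four indices that are not a block involve two nonadjacent elements of $\Gamma$, because $\Gamma$ has no triangles. The corresponding lines are skew, which settles $j=4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.patterns}]
It remains to destroy the symmetries of $T_0$. Call the number of blocks containing an element its \emph{valency}. Number $I_0=\{1,\dots,q\}$ so that $1$ and $q$ have different valencies. This is possible, since $a$ has $n+1$ neighbors in $\Gamma$ and a flat has fewer. All valencies in $T_0$ are between $3$ and $q/2-1$. Let $T$ be obtained from $T_0$ by adding new elements $*,0',1',\dots,q'$ and new blocks
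\[
J_i=\{*,\,i,\,(i-1)',\,i'\},\qquad i=1,\dots,q.
\]
This is again a pattern.

We add the planes one at a time. Each of $\Pi_*$, $\Pi_{0'}$ is any plane missing all points $p_J$ of the arrangement built so far. When $\Pi_{i'}$ is added, the triple $\{*,i,(i-1)'\}$ is a vertex, and $\Pi_{i'}$ is any plane through its point that misses the other points $p_J$. (Such planes contain no line $\ell_{ij}$, as each of these lines has at least two points $p_J$.) Every step is an elementary fibration. Hence, the composition
\begin{equation}\label{e.chain}
R(T)\to R(T_0)\to\Lambda\to U'\to U\to V
\end{equation}
is an invariant rational fibration.

In $T$, the element $*$ has valency $q$, the elements of $I_0$ have valencies between $4$ and $q/2$, and the others have valency at most $2$. So an automorphism fixes $*$, preserves $I_0$, and permutes the blocks $J_i$. Since $|J_i\cap J_j|=2$ exactly when $|i-j|=1$, it acts on $I_0$ either identically or by $i\mapsto q+1-i$. The latter contradicts the numbering. Thus, the automorphism preserves each $J_i$, and therefore it fixes each $i'$.
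\end{proof}

\section{Surfaces with prescribed tropes}\label{s.tropes}
\subsection{The set-up}
Fix a pattern $T$ on $I=\{1,\dots,m\}$, $m\ge4$, and an integer $k\ge m^2$. We construct a finite set $\Sigma$, each element of which has a \emph{type}, a nonempty subset of $I$. The set $\Sigma$ consists of
\begin{itemize}
\item one element of type $J$ for each vertex $J$;
\item for each pair $i\ne j$, elements of type $\{i,j\}$, so many that exactly $k$ elements have a type containing $\{i,j\}$;
\item for each $i$, elements of type $\{i\}$, so many that the set $\Sigma_i$ of all elements whose type contains $i$ has cardinality $k(2k-1)$.
\end{itemize}
This is possible, since a pair lies in at most $m-2$ vertices. We have the estimates
\begin{equation}\label{e.count}
\#\{\text{type }\{i\}\}\ge k(2k-m),\qquad
\#\{\text{type of size}\ge2\}\le\binom m2k<k^2 .
\end{equation}
Let $\K(T,k)$ be the code on $\Sigma$ generated by the $m$ words $c_i=(\Sigma_i,1)$.

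\begin{theorem}\label{t.tropes}
If $T$ is asymmetric and $k\ge m^2$, then each surface in $\M_{2k}(\K(T,k))$ has exactly $m$ tropes, and these tropes have a unique numbering that makes them a realization of $T$. The resulting map $\M_{2k}(\K(T,k))\to R(T)$ is a rational fibration.
\end{theorem}

Given a realization $\Pi_i=\{L_i=0\}$ and a subset $J\subset I$, put
\[
\Delta_J=\prod_{i\notin J}L_i,\qquad\Delta=L_1\cdots L_m.
\]
We abbreviate $\Delta_i=\Delta_{\{i\}}$ and $\Delta_{ij}=\Delta_{\{i,j\}}$.

\subsection{The parameter space}
In view of Lemma~\ref{l.tropes}(3), we look for square roots that have \emph{opposite} values on all lines $\ell_{ij}$. For a realization of $T$, let $W$ be the kernel of the map
\[
\rho\colon\bigoplus_iH^0(\Pi_i,\OO(k))\to\bigoplus_{i<j}H^0(\ell_{ij},\OO(k)),\qquad(w_i)\mapsto\bigl((w_i+w_j)|_{\ell_{ij}}\bigr).
\]

\begin{lemma}\label{l.bundle}
The dimension of $W$ is the same for all realizations of $T$.
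\end{lemma}

\begin{proof}
Taking $w_i=\Delta_{ij}G$ and all other components zero, we see that the image of $\rho$ contains all multiples of $\Delta_{ij}$ in the summand $H^0(\ell_{ij},\OO(k))$. The divisor of $\Delta_{ij}$ on $\ell_{ij}$ is
\[
Z_{ij}=\sum_{J\supset\{i,j\}}(|J|-2)\,p_J,
\]
where $J$ runs over vertices. Its degree is $m-2\le k$. Hence, $\rho$ has the same cokernel as the induced map to $\bigoplus H^0(Z_{ij},\OO(k))$.

The latter map depends only on the $1$-jets of the $w_i$ at the points $p_J$, $J\ni i$. These jets can be prescribed independently: the forms $\Delta_J^2G$ of degree $k$ have an arbitrary $1$-jet at $p_J$ and zero $1$-jets at all other points $p_{J'}$. Thus, the cokernel is a direct sum over the vertices $J$, and each summand is determined by the germs at $p_J$ of the planes $\Pi_i$, $i\in J$. All triples of concurrent planes without a common line are projectively equivalent, and so are all quadruples of concurrent planes no three of which have a common line. Therefore, the dimension of a summand depends only on $|J|$.
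\end{proof}

Since $R(T)$ is reduced, the spaces $W$ form a vector bundle $\W$ on it. By Lemma~\ref{l.glue}, for each $w=(w_i)\in W$ there is a form $F\in S_d$ such that
\begin{equation}\label{e.F}
F|_{\Pi_i}=w_i^2\qquad\text{for all }i,
\end{equation}
and $F$ is unique modulo $\Delta S_{d-m}$. Restriction to the planes embeds $S_d/\Delta S_{d-m}$ as a subbundle in $\bigoplus H^0(\Pi_i,\OO(d))$. Over $\PP(\W)$, the vectors $(w_i^2)$ span a line subbundle of this subbundle. Its preimage in $S_d$ is a vector bundle $\E$ on $\PP(\W)$. A point of $\PP(\E)$ is a triple $((\Pi_i),[w],[F])$ such that $(F|_{\Pi_i})$ is a multiple of $(w_i^2)$.

Suppose that the surface $X=\{F=0\}$ of such a triple is nodal. Then it contains no plane, so we can rescale $F$ to satisfy \eqref{e.F}, and all $\Pi_i$ are tropes. Define the \emph{type} of a node $p$ as $\{i\mid p\in\Pi_i\}$. At a point $p_J$, the relations $w_i+w_j=0$ for three indices force $w_i(p_J)=0$. So $p_J\in X$, and $p_J$ is a node by Lemma~\ref{l.tropes}(2). By the same lemma, each line $\ell_{ij}$ contains $k$ nodes and each plane $\Pi_i$ contains $k(2k-1)$ nodes. Consequently, the nodes of $X$ on $\bigcup\Pi_i$ are in a type preserving bijection with $\Sigma$.

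\begin{definition}
Let $\Par\subset\PP(\E)$ be the set of the triples for which $X$ is nodal and all its nodes lie on $\bigcup\Pi_i$.
\end{definition}

Equivalently, $X$ is nodal with at most $|\Sigma|$ nodes. By Lemma~\ref{l.constant}, $\Par$ is an open $\Q$-subvariety of $\PP(\E)$.

\subsection{The existence of nodal surfaces}

\begin{proposition}\label{p.exist}
Over each realization of $T$ there is a point of $\Par$ for which all curves $C_i=\{w_i=0\}\subset\Pi_i$ are smooth. Hence, $\Par\to R(T)$ is a rational fibration.
\end{proposition}

\begin{proof}
Fix the realization. We first show that a general $w\in W$ has the following properties:
\begin{enumerate}
\item[(a)] each curve $C_i^\circ:=C_i\smallsetminus\bigcup_{j\ne i}\Pi_j$ is smooth;
\item[(b)] the zeros of $w_i$ on $\ell_{ij}$ other than the points $p_J$ are simple;
\item[(c)] every form $F$ satisfying \eqref{e.F} has a node at each point $p_J$.
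\end{enumerate}
The space $W$ contains all vectors with a single nonzero component $w_i=\Delta_iG$, and all vectors with two nonzero components $w_i=\Delta_{ij}G$, $w_j=-\Delta_{ij}G$. So (a) and (b) follow from Bertini's theorem.

For (c), recall that $w_i(p_J)=0$ for all $i\in J$. Hence, $F$ is singular at $p_J$, and its quadratic part restricts on each $\Pi_i$, $i\in J$, to the square of the linear part of $w_i$. A ternary quadratic form is determined by its restrictions to three planes. Thus, the quadratic part is a polynomial function of $w$ alone, and it suffices to find one $w$ for which it is nondegenerate. Choose linear forms $x,y,z$ vanishing at $p_J$ so that, after rescaling,
\[
L_i=t_i^2x+2t_iy+z\qquad(i\in J)
\]
for distinct numbers $t_i$. This is possible because $|J|\le4$. The forms $u_i=t_ix+y$ satisfy
\[
u_i+u_j=\frac{L_i-L_j}{t_i-t_j},\qquad u_i^2=y^2-xz+xL_i .
\]
Take a form $G$ of degree $k-m+|J|-1$ with $G(p_J)\ne0$. Put $w_i=\Delta_JGu_i$ for $i\in J$ and $w_i=0$ for $i\notin J$. Then $w\in W$, and the quadratic part at $p_J$ is a nonzero multiple of $y^2-xz$. This proves (c).

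Now fix $w$ with (a)--(c) and one solution $F_0$ of \eqref{e.F}. Let $F=F_0+\Delta H$ with $H\in S_{d-m}$ general. We examine the points of $X$ other than the $p_J$.

\smallskip\noindent$\bullet$ \emph{Points on none of the planes.} Here $X$ is smooth by Bertini's theorem.

\smallskip\noindent$\bullet$ \emph{Points on one plane $\Pi_i$.} Extend $w_i$ to $\PP^3$ and write $F_0=w_i^2+L_iB_0$. Then $F=w_i^2+L_iB$ with $B=B_0+\Delta_iH$, and the singular points in question are the zeros of $B$ on $C_i^\circ$. By (a) and Bertini's theorem, these zeros are simple. So $dw_i$, $dL_i$, $dB$ are independent there, and the points are nodes.

\smallskip\noindent$\bullet$ \emph{Points on two planes $\Pi_i$, $\Pi_j$.} These are the finitely many zeros $p$ in (b), and they do not depend on $H$. The form $F$ is singular at $p$. In suitable affine coordinates $x=L_i$, $y=L_j$, $z$, its quadratic part restricts to $(z+ay)^2$ on $x=0$ and to $(z+bx)^2$ on $y=0$. Hence, it equals $(z+ay+bx)^2+cxy$. The term $\Delta H$ contributes $\Delta_{ij}(p)H(p)$ to $c$. Thus, $c\ne0$ for general $H$, and $p$ is a node.

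\smallskip
We have found a point of $\Par$. The points of $C_i\smallsetminus C_i^\circ$ are nodes of $X$, so $C_i$ is smooth there by Lemma~\ref{l.tropes}(1). Finally, the image of $\Par$ in $\PP(\W)$ is open and projects onto $R(T)$, which exhibits $\Par\to R(T)$ as a composition of two elementary fibrations.
\end{proof}

\subsection{The computation of the code}

\begin{proposition}\label{p.code}
For each point of $\Par$, any type preserving bijection $\Sing X\to\Sigma$ takes $\K(X)$ to $\K(T,k)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l.tropes}(1), the words $c_i$ belong to $\K(X)$, and we need to show that they generate it. The fibers of $\Par\to R(T)$ are connected, and $\dim\K(X)$ is locally constant. So we may assume that all curves $C_i$ are smooth, hence irreducible.

Fix $i$, write $F=w_i^2+L_iB$, and consider the forms
\[
F_G=F+L_i\Delta_i^2G,\qquad G\in S_{d-2m+1}.
\]
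They satisfy \eqref{e.F} with the same $w$, and they give points of $\Par$ for all $G$ in a Zariski open neighborhood $\Omega$ of $0$. The difference $F_G-F$ vanishes doubly along $\Pi_j$ for $j\ne i$, so the nodes on these planes do not depend on $G$. The remaining nodes have type $\{i\}$, and they are the zeros of $B+\Delta_i^2G$ on $C_i^\circ$.

Embed $C_i^\circ$ in a projective space by $(B:\Delta_i^2G_1:\dots:\Delta_i^2G_r)$, where $G_1,\dots,G_r$ is a basis of $S_{d-2m+1}$. The nodes of type $\{i\}$ are then cut out by hyperplanes that fill a Zariski open subset of the dual space. The monodromy group of a general hyperplane section of an irreducible projective curve is the full symmetric group, see~\cite[Chapter III, \S1]{ACGH}. Thus, loops in $\Omega$ realize all permutations of the nodes of type $\{i\}$, and they fix all other nodes. By Lemma~\ref{l.constant}, these permutations preserve $\K(X)$.

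Let $u=(N,\epsilon)\in\K(X)$, and let $\tau$ be a transposition of two nodes of type $\{i\}$. The word $u+\tau u$ has $\epsilon=0$ and at most two nodes, so it is zero by Proposition~\ref{p.weight}(2). Hence, for each $i$, the set $N$ contains either all nodes of type $\{i\}$ or none. Adding some of the words $c_i$ to $u$, we get a word all of whose nodes have types of size at least $2$. By \eqref{e.count}, it has fewer than $k^2$ nodes, and by Proposition~\ref{p.weight} it is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{t.tropes}}
Put $\M=\M_{2k}(\K(T,k))$. By Proposition~\ref{p.code}, the assignment $((\Pi_i),[w],[F])\mapsto[F]$ is a morphism of $\Q$-varieties $\Phi\colon\Par\to\M$. In view of Proposition~\ref{p.exist}, it suffices to show that $\Phi$ is an isomorphism and that the $\Pi_i$ are the only tropes.

\smallskip\noindent\emph{Surjectivity.}
Let $X=\{F=0\}$ be any nodal surface of degree $2k$ with a bijection $\Sing X=\Sigma$ identifying $\K(X)$ with $\K(T,k)$. By Proposition~\ref{p.weight}(1), each $\Sigma_i$ is the set of nodes on a trope $\Pi_i$. These tropes are distinct, since the sets $\Sigma_i$ are. By Lemma~\ref{l.tropes}(2), any three of them meet in a single point. This point must be the element of $\Sigma$ whose type is the vertex containing the three indices. It lies on a fourth plane exactly when the four indices form a block. Hence, $(\Pi_i)\in R(T)$.

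Write $F|_{\Pi_i}=w_i^2$, and choose the signs of $w_2,\dots,w_m$ so that $\varepsilon_{1j}=-1$ for all $j>1$. Since any three of the tropes meet at a node, Lemma~\ref{l.tropes}(3) gives $\varepsilon_{ij}=-1$ for all $i\ne j$. Thus, $w\in W$, and $((\Pi_i),[w],[F])\in\Par$.

\smallskip\noindent\emph{Injectivity.}
A word of $\K(T,k)$ with $\epsilon=1$ is a sum of an odd number of the $c_i$. If there are at least three summands, then by \eqref{e.count} the word has at least $3k(2k-m)>k(2k-1)$ elements. By Lemma~\ref{l.tropes}(1), it follows that the planes $\Pi_i$ of a point of $\Par$ are the only tropes of its surface. Two numberings of these planes that realize $T$ differ by an automorphism of $T$, so they coincide. Finally, $F$ determines each $w_i$ up to sign. Since $w_i|_{\ell_{ij}}\ne0$ by Lemma~\ref{l.tropes}(2), the condition $w\in W$ leaves only a common sign. Thus, $[F]$ determines $[w]$.

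\smallskip\noindent\emph{The inverse map.}
By Lemma~\ref{l.constant}, a bijection $\Sing X=\Sigma$ as above extends to a neighborhood of $X$ in $\M$, with the nodes depending holomorphically on the surface. Each plane $\Pi_i$ is locally spanned by three nodes, so it varies holomorphically. The squaring map on nonzero ternary forms of degree $k$ is an unramified double covering of a submanifold of the space of forms of degree $2k$. Hence, the square roots $w_i$ can be chosen holomorphic as well, and the signs $\varepsilon_{ij}$ are constant by continuity. Therefore, $\Phi^{-1}$ is holomorphic. It follows that $\Phi$ is \'etale and bijective. So it is an isomorphism over $\CC$, and hence over $\Q$.
\qed

\section{Applications}\label{s.appl}
\subsection{Universality}
\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $T$ be the pattern given by Theorem~\ref{t.patterns}, and let $m$ be the number of its elements. For $d=2k\ge2m^2$, put $\K=\K(T,k)$. By Theorem~\ref{t.tropes}, the composition
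\[
\pi\colon\M_d(\K)\to R(T)\to V
\]
is a rational fibration. It is $\PGL_4$-invariant, since the first map is equivariant and the second one is invariant. The number of nodes is $\nu\le mk(2k-1)$, so that
\[
2\nu+4\le md^2+4\le(d-4)d^2+4\le b_2.
\]
The last statement of the theorem now follows from Lemma~\ref{l.type}.
\end{proof}

\subsection{Real representatives}
\begin{proof}[Proof of Corollary~\ref{c.real}]
(1) Let $V$ be the conic $x^2+y^2+z^2=0$ in $\PP^2$. Then $\M_d(\K)$ is smooth, connected, and defined over $\Q$, so it is a single real deformation class. If a surface $X$ in it were projectively equivalent to $\bar X$, we would have $\pi(X)=\pi(\bar X)=\overline{\pi(X)}$. This is impossible, as $V(\R)=\varnothing$. In particular, no surface in the class is invariant under any real structure on $\PP^3$.

(2) Let $V\subset\Aff^1\times\PP^2$ be given by $a^2=2$ and $x^2+y^2=az^2$. It has two components, both real, which are interchanged by the Galois group. Only the one with $a=\sqrt2$ has real points. The preimages of these components under $\pi$ are the required classes.
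\end{proof}

\subsection{Fields of definition}
\begin{proof}[Proof of Corollary~\ref{c.arith}]
Let $V=\operatorname{Spec}\Q[x]/(f)$, where $f$ is irreducible. The deformation classes in $\M_d(\K)$ are in a Galois equivariant bijection with the roots of $f$. Their number $\deg f$ is arbitrary, and each nontrivial element of $\operatorname{Gal}(\bar\Q/\Q)$ moves a root of some $f$. For the last statement, let $V$ be Selmer's cubic $3x^3+4y^3+5z^3=0$, which has points over all completions of $\Q$ but not over $\Q$, see~\cite{Selmer}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.hard}]
Start with any simple matroid of rank $3$ on $n$ elements. We may assume that it has four elements no three of which lie in a flat; otherwise, all elements but one lie in one flat, and the matroid is realizable over $\Q$. The constructions of \S\ref{s.arr} give an asymmetric pattern $T$ on $m=O(n^2)$ elements and a rational fibration $R(T)\to U$, see \eqref{e.chain}. Take $k=m^2$. The code $\K(T,k)$ has length $O(m^5)$ and $m$ generators, and it is computed in polynomial time. By Theorem~\ref{t.tropes}, for a subfield $K\subset\CC$, it is the code of a nodal surface of degree $2k$ defined over $K$ if and only if the matroid is realizable over $K$.

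The realizability of matroids of rank $3$ over $\R$ is complete for the existential theory of the reals, see~\cite{Mnev,KMM}. Its decidability over $\Q$ is equivalent to that of Hilbert's tenth problem over $\Q$, see~\cite{Sturmfels}.
\end{proof}

\begin{remark}
Theorem~\ref{t.main} describes the part of $\M_d(\nu)$ with a given homological type, and it makes no claim about the other components of $\M_d(\nu)$. The bound $d\ge2m^2$ is effective but large, and the least degree in which a real class of nodal surfaces has no real member remains unknown to us. Surfaces of odd degree have no tropes, and we do not know whether the theorem extends to them.
\end{remark}

\end{document}
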